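# Sharp uniformity guarantees for random lattices: the threshold for smooth sphere coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reduction modulo a lattice of covolume one hashes a uniform point of a ball of volume $V$ in $\mathbb R^n$ to a torus. The output density is within $1\pm\varepsilon$ of uniform exactly when the balls centered at the lattice points cover every point of space $(1\pm\varepsilon)V$ times. The volume needed for such a smooth covering was known to lie between $\Omega(n)$ and $O(n^2)$. We determine it for a Haar-random lattice: it is $(1+o(1))\,n\ln n/(2I(1+\varepsilon))$, where $I(b)=b\ln b-b+1$. We also find the asymptotics of the largest and smallest multiplicities at every density of order $n\ln n$. The proof compares the moments of the lattice point count with Poisson moments, up to orders well beyond the range in which a random lattice is universal.

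## I. Introduction

Adding noise to a lattice point until the result looks uniform is a basic operation in lattice cryptography [15]. Closeness in total variation distance can usually be deduced from a second moment. Pointwise closeness is much more demanding. For noise that is uniform on a convex body, it requires all translates of the body to contain nearly the same number of lattice points.

Ordentlich, Regev, and Weiss [17], following a question of Klartag, called such arrangements *smooth coverings*. They proved that a random lattice gives one at density $O(n^3)$, whereas non-lattice arrangements achieve $O(n\ln n)$. Their proof relies on the linear hashing bounds of Dhar and Dvir [5]. Lund [14] lowered the lattice bound to $O(n^2)$ and showed that no hashing theorem for arbitrary sets can do better in this reduction. These results hold for every convex body, and they are also the best published ones for the ball, where the known lower bound is $\Omega(n)$ [3].

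More is known if every point only has to be covered once. After the work of Li and Liu [13], density $O(n\ln n)$ was attained by specially constructed lattices [16]. These results do not bound the multiplicity from above. For arbitrary ball coverings the record is Dumer's $(\frac12+o(1))n\ln n$ [6]. Bukh, Gao, Liu, Pikhurko, and Sun [1] attained it with multiplicity at most $(1.795\ldots+o(1))n\ln n$, improving on Erdős and Rogers [7].

A related bound for hash functions is due to Pathegama and Barg [18]. They split the $k$-th moment of the load of a hash bucket according to the coincidences among the inputs, and find that $k^*$-universality bounds it by a Poisson moment. This controls the Rényi divergence of order $k$. With $e^m$ buckets it also controls the divergence of order $\infty$, at an additive cost of $m/k$. A lattice is universal only up to order about $n$, while the torus effectively has $m\approx\frac12n\ln n$. A direct transfer therefore loses a factor $\sqrt n$ in the load, and what is needed is Poisson behavior at order $n\ln n$.

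*Our results.* We prove this behavior (Theorem III.2) and a matching converse (Theorem V.1). Together they give the threshold for smooth sphere coverings by a random lattice (Theorem III.1), which is about $\varepsilon^{-2}n\ln n$ for small $\varepsilon$. They also give the extreme multiplicities (Theorem V.2). In particular, the multiplicity constant $1.795\ldots$ of [1] can be replaced with $e/2=1.359\ldots$, even for lattices.

To pass order $n$, we deform the lattice by a Brownian motion and split by coincidences at each instant. The coinciding terms produce the Poisson generating function. Universality of order below $n$ suffices to control the remaining terms.

Several ingredients have precedents. A randomly evolving quadratic form was used by Klartag [11] for packings. Exponential potentials for bucket loads appear in [10], and the resolution $n^{-1/2}$ in Section IV is Dumer's [6]. The treatment of the logarithm of a partition function in Section V goes back to Comets and Neveu [2]. Poisson approximation of random lattices, as in [12], is available for volumes at most $cn$ and with error $e^{-cn}$, whereas we need events of probability $n^{-n/2}$.

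## II. Preliminaries

Throughout, $n\to\infty$, $\ell=\ln n$, and $C$ denotes absolute constants. Let $B_r$ be the closed ball of radius $r$ about the origin, and let $r_V$ be the radius for which its volume is $V$. For $p\in\mathbb R^n$ put $v(p)=\ln\operatorname{vol}B_{|p|}$, and put $\hat p=p/|p|$ if $p\neq0$. All lattices have covolume one. Integrals in $x$ are over the torus $\mathbb R^n/L$.

### A. Measures of uniformity

Let $N_V(x)=|(L+x)\cap B_{r_V}|$. A uniform point of $B_{r_V}$, reduced modulo $L$, has density $N_V/V$. Its Rényi divergences from the uniform distribution are
$$D_k=\frac1{k-1}\ln\int (N_V/V)^k\,dx,\qquad D_\infty=\ln\max_x N_V(x)/V .$$
Following [17], define
$$\eta_L(V)=\max_x|N_V(x)/V-1|,\qquad \Phi_L(\varepsilon)=\sup\{V:\eta_L(V)>\varepsilon\}.$$

### B. Poisson moments

For a $k^*$-universal hash function with mean bucket load $V$, the bound of [18] on the $k$-th moment of the load is $\sum_l {k\brace l}V^l$. This is the $k$-th moment of a Poisson variable. We work with its generating function,
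$$1+\sum_{k\ge1}\frac{\lambda^k}{k!}\sum_{l=1}^k{k\brace l}V^l=\exp\big((e^\lambda-1)V\big),\tag{1}$$
and with the associated rate function $I(b)=b\ln b-b+1$.

### C. Random lattices

Let $\mu_n$ be the Haar probability measure on lattices. We use two published results. The first is the universality property of random lattices.

**Proposition II.1** (Siegel, Rogers [19]). *For $1\le j<n$ and Borel $f\ge0$,*
$$\mathbb E_{L\sim\mu_n}\sum_{z_1,\dots,z_j\in L\ \text{linearly independent}}f(z_1,\dots,z_j)=\int_{(\mathbb R^n)^j}f .$$

**Proposition II.2** ([17, Theorem 1.3]). *For $n>25$ and $\varepsilon,\delta\in(0,1)$,*
$$\mu_n\big\{\Phi_L(\varepsilon)\ge2^{112}(\varepsilon^2\delta)^{-6.5}n^3\big\}<\delta .$$

## III. Poisson moments and uniformity guarantees

We first state the main result.

**Theorem III.1.** *Fix $\varepsilon\in(0,1)$ and let $L\sim\mu_n$. Then, in probability,*
$$\frac{\Phi_L(\varepsilon)}{n\ln n}\longrightarrow\frac1{2I(1+\varepsilon)} .$$

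The upper bound is a consequence of the next theorem, the lattice counterpart of the moment bound in [18]. For fixed $K\ge1$, call $(V,\lambda)$ *admissible* if
$$|\lambda|\le K,\qquad n\ell/K\le V\le Kn^{88},\qquad |e^\lambda-1|V\le Kn\ell .$$

**Theorem III.2.** *For admissible $(V,\lambda)$, with probability at least $1-n^{-4}$,*
$$\ln\int e^{\lambda N_V(x)}dx\le(e^\lambda-1)V+o(n\ell),\tag{2}$$
$$\max_x\lambda N_V(x)\le(e^\lambda-1)V+(\tfrac12+o(1))n\ell .\tag{3}$$
*The error terms depend only on $K$ and $n$.*

This section establishes a tail estimate, from which Theorem III.2 is deduced in Section IV. We begin with the properties of a typical lattice that we need. Put $R=r_{\exp(\ell^3)}$ and
$$\kappa(p,q)=\frac{n\langle\hat p,\hat q\rangle^2-1}{n-1},\qquad \kappa(h,h')=\sum_{p,q}h_ph'_q\,\kappa(p,q).$$
The kernel $\kappa$ is positive semidefinite, and $\kappa(p,p)=1$.

A *weight* on $L+x$ is a function $h:(L+x)\setminus\{0\}\to[0,1]$ of total mass at most $n\ell^3$, with mass at most $1$ outside $B_R$. Fix $\delta\in(0,1/20]$ and put $\xi=n^{-1/2+\delta}$. A shift $x$ is *generic* if $\operatorname{dist}(2x,L)\ge\xi R$. A pair $(x,x')$ is *generic* if both shifts are generic and $\operatorname{dist}(x\pm x',L)\ge\xi R$.

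**Proposition III.3.** *There is a set of lattices, called regular, of measure at least $1-2n^{-11}$, with the following properties.*

*(a) Nonzero vectors of $L$ have length at least $0.9R$.*

*(b) $\eta_L(V)\le1/n$ for all $V\ge n^{88}$.*

*(c) Every translate of $L$ has $O(n/\ell)$ points with $v(p)<-\ell^2$.*

*(d) For all $x,x'$ and all weights $h$ on $L+x$ and $h'$ on $L+x'$,*
$$\kappa(h,h)\le2\sum h_p^2+n^{1-\delta/2},\tag{4}$$
$$\Big|\kappa(h,h)-\sum h_p^2\Big|\le n^{1-\delta/2}\quad\text{if $x$ is generic},\tag{5}$$
$$|\kappa(h,h')|\le n^{1-\delta/2}\quad\text{if $(x,x')$ is generic}.\tag{6}$$

The proof is in the Appendix. Inequality (5) says that only the terms with $p=q$ matter. The factor $2$ in (4) is needed because $L+x$ is symmetric when $2x\in L$.

### A. Deforming the lattice

Let $H_t$ be Brownian motion in the space of traceless symmetric matrices, normalized so that $\operatorname{Var}\operatorname{tr}(H_1F)=\|F\|_F^2/(n(n-1))$ for $F$ in this space. Then $\mathbb EH_1^2=\frac{n+2}{2n^2}\mathrm{Id}$. Let $g_t\in SL_n(\mathbb R)$ solve the Stratonovich equation $dg_t=\circ\, dH_t\,g_t$ with $g_0=\mathrm{Id}$.

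Independently of $H$, take $L\sim\mu_n$ and a uniform $x\in\mathbb R^n/L$. Each lattice $L_t=g_tL$ has law $\mu_n$. For $p\ne0$ and $p_t=g_tp$, Itô's formula gives
$$d|p_t|^2=2p_t^{\mathsf T}dH_t\,p_t+\tfrac{n+2}{n^2}|p_t|^2dt .$$
Hence
$$dv(p_t)=dW^p_t+\tfrac12dt,\qquad d\langle W^p,W^q\rangle_t=\kappa(p_t,q_t)\,dt,\tag{7}$$
where each $W^p$ is a standard Brownian motion.

Fix admissible $(V,\lambda)$, and put $a=e^\lambda-1$, $w=\ln V$, and $T=4\ell^2$. With $\zeta$ a standard Gaussian, define
$$\psi(v)=\frac1{1+e^{\ell^2(v-w)}},\qquad u(t,v)=\mathbb E\,\psi\Big(v+\zeta\sqrt{T-t}+\frac{T-t}2\Big).$$
By (7), $u(t,v(p_t))$ is a martingale. Writing primes for derivatives in $v$, we have $0\le-u'\le\ell^2u$ and
$$\int u(t,v)e^vdv=\int\psi(v)e^vdv=(1+o(1))V .$$
Since $\psi(v)\le e^{-\theta(v-w)}$ for $0\le\theta\le\ell^2$, the choices $\theta=1/4$ and $\theta=2$ give
$$u(0,v)\le e^{-\ell^2/9}\ \ (v\ge-\ell^2),\qquad u(t,v)\le V^2e^{T-2v}.\tag{8}$$

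Let $\varphi=\ln(1+au)$ and $\varphi'_p=\varphi'(t,v(p_t))$, and set
$$U_t=\sum_{p\in L+x}u(t,v(p_t)),\qquad Y_t=\sum_{p\in L+x}\varphi(t,v(p_t)).$$
The terms and their derivatives decay as $|p|^{-2n}$, so Itô's formula applies termwise. It gives
$$Y_t-Y_0=M_t-\frac12\int_0^t\sum_p(\varphi_p')^2ds,\qquad \langle M\rangle_t=\int_0^t\sum_{p,q}\varphi'_p\varphi'_q\,\kappa(p_s,q_s)\,ds,\tag{9}$$
where $M$ is a continuous local martingale. If only the terms $p=q$ were present in $\langle M\rangle$, then $e^{Y_t}$ would be a local martingale, as it is for a Poisson process. This resembles the split by coincidences in [18].

**Lemma III.4.** *If $L$ is regular, then $U_0=(1+o(1))V$ and $Y_0=aV+o(n\ell)$, uniformly in $x$.*

*Proof.* By (c), the points with $v<-\ell^2$ contribute $o(V)$ to $U_0$. By (b) and (8), those with $-\ell^2\le v\le88\ell$ contribute $o(1)$. For the remaining points, (b) and integration by parts give the contribution
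$$(1+O(1/n))\int_{88\ell}^\infty u(0,v)e^vdv+o(1)=(1+o(1))V .$$
Also $\sum_pu(0,v(p))^2=o(V)$ by (c) and (8). It remains to use $\varphi=au+O_K(|a|u^2)$ and $|a|V\le Kn\ell$. ∎

### B. The tail estimate

Let $\mathcal G$ be the event that $L$ is regular and that the set of $t\le T$ for which $L_t$ is irregular has measure less than $n^{-5}$. By Fubini's theorem and Markov's inequality, $\Pr(\mathcal G)\ge1-n^{-5}$.

**Proposition III.5.** *Let $\Delta=n^{1-\delta/3}$. For $0\le y\le\frac34n\ell$,*
$$\Pr\Big(\mathcal G\ \text{and}\ \max_{t\le T}(Y_t-Y_0)\ge y+\Delta\Big)\le4e^{-y}.$$

*Proof.* Let $\tau$ be the first time at which $|a|U_t$ reaches $n\ell^3$ or the accumulated irregular time reaches $n^{-5}$, capped at $T$. Put $\tau=0$ if $L$ is irregular.

All $\varphi'_p$ have the same sign, and $|\varphi_p'|\le e^K\ell^2|a|u$. Thus, before $\tau$, the numbers $h_p=|\varphi_p'|/\ell^3$ lie in $[0,1]$ and have total mass at most $n\ell^3$. At regular times they form a weight, by (b) and (8). The irregular times contribute $o(1)$ to each integral in (9). Therefore, for $t\le\tau$, inequalities (4) and (5) give
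$$\tfrac12(Y_t-Y_0)\le\tfrac12M_t-\tfrac18\langle M\rangle_t+\tfrac12\Delta,\tag{10}$$
$$\big|Y_t-Y_0-M_t+\tfrac12\langle M\rangle_t\big|\le\Delta\quad\text{if $g_sx$ is generic for $L_s$ at all $s<t$}.\tag{11}$$

Condition on $L$ and $x$, and apply the maximal inequality to the supermartingales $\exp(\theta M-\theta^2\langle M\rangle/2)$ for $\theta=\frac12$ and $\theta=1$. For any $y\ge0$, the event $\max_{t\le\tau}(Y_t-Y_0)\ge y+\Delta$ has probability at most $e^{-y/2}$. The probability that it occurs while the shift stays generic is at most $e^{-y}$.

Three exceptional events remain.

1. *The sum $|a|U_t$ reaches $n\ell^3$ by time $\tau$, with $L$ regular.* Use the process $Y$ with $|a|$ in place of $a$, for which $\tau$ is the same. This process starts below $2Kn\ell$ and reaches at least $e^{-K}n\ell^3$. By the bound $e^{-y/2}$, the probability is at most $e^{-n\ell^2}$.

2. *Initially $\operatorname{dist}(2x,L)<2\xi R$.* Since $2x$ is uniform on the torus, the probability is at most
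$$(2\xi)^ne^{\ell^3}\le n^{-(1/2-2\delta)n}\le n^{-0.4n}.$$

3. *Event 2 fails, but the shift later ceases to be generic.* Then some $z\in2x+L$ with $|z|\ge2\xi R$ enters $B_{\xi R}$. Average the number of such $z$ over $x$. By (7) and the reflection principle, the probability is at most
$$\int_{n\ln2}^\infty e^{\ell^3+s}e^{-s^2/(2T)}ds\le e^{-n\ell^2}.$$

Event 2 is determined at time $0$. Thus the probability in the statement is at most
$$e^{-y}+n^{-0.4n}e^{-y/2}+2e^{-n\ell^2}\le4e^{-y}.\qquad∎$$

## IV. From moments to pointwise uniformity

Put $\epsilon_n=\ell^{-1/4}$. If $L_T$ is regular, then (b) and the definition of $\psi$ imply
$$N_{Ve^{-\epsilon_n}}-1\le Y_T/\lambda\le N_{Ve^{\epsilon_n}}+1\qquad(\lambda\ne0),\tag{12}$$
where the counts refer to $L_T+g_Tx$. Indeed, each term $\ln(1+a\psi)/\lambda$ lies in $[0,1]$. The number of points with $v\le w+i$ is at most $n^{89}e^i$ for $i\ge0$. Finally, $\psi$ is within $e^{-\ell^2|v-w|}$ of the indicator of $\{v\le w\}$.

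The next lemma shows that the torus effectively consists of $n^{n/2+o(n)}$ buckets.

**Lemma IV.1.** *Let $L$ be regular, $n\le V\le Kn^{88}$, and $\rho=r_1/(\ell\sqrt n)$. For every $x$, at least half of the points $z\in B_\rho$ satisfy*
$$N_{Ve^{-\epsilon_n}}(x+z)\le N_V(x)\le N_{Ve^{\epsilon_n}}(x+z).$$

*Proof.* Let $z$ be uniform in $B_\rho$. For a unit vector $\theta$ and $s\ge0$, we have $\Pr(\langle z,\theta\rangle\ge s)\le e^{-ns^2/(2\rho^2)}$.

Suppose that $|p|\le r_V$ and $|p+z|>r_Ve^{\epsilon_n/n}$. Expanding the square gives $\langle\hat p,z\rangle\ge r_V\epsilon_n/(2n)$, which has probability at most $e^{-\ell^{3/2}/8}$.

Suppose that $|p|>r_V$ and $|p+z|\le r_Ve^{-\epsilon_n/n}$. Then $-\langle\hat p,z\rangle\ge r_1(v(p)-w+\epsilon_n)/n$, which has probability at most $\exp(-\ell^2(v(p)-w+\epsilon_n)^2/2)$.

By (b), the sum of these probabilities over $p\in L+x$ is $o(1)$. ∎

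*Proof of Theorem III.2.* We may assume $\lambda\ne0$. Run the process with volume $Ve^{2\epsilon_n}$ if $\lambda>0$, and with $Ve^{-2\epsilon_n}$ if $\lambda<0$, doubling $K$. This changes $aV$ by $o(n\ell)$.

Apply Lemma III.4, Proposition III.5, and Markov's inequality. With probability at least $1-n^{-4}$, the lattice $L_T$ is regular and, for every integer $0\le y\le\frac34n\ell$,
$$\operatorname{vol}\{x:Y_T\ge aV+o(n\ell)+y\}\le n^7e^{-y}.\tag{13}$$

By (12) and Lemma IV.1, each value $\lambda N_V(x)$ for $L_T$ is at most $Y_T+K$ on half of a ball of radius $\rho$. This ball has volume $(\ell\sqrt n)^{-n}$, and it embeds in the torus by (a). Taking $y=\lceil\frac12n\ell+2n\ln\ell\rceil$ in (13) proves (3).

By (12), we also have $\lambda N_V\le Y_T+K$ pointwise. By (3), the range of $y$ in (13) includes all values of $\lambda N_V$ above $aV+o(n\ell)$. Summing over $y$ proves (2). Finally, $L_T\sim\mu_n$. ∎

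*Proof of the upper bound in Theorem III.1.* Fix $c>1/(2I(1+\varepsilon))$, and choose $0<\varepsilon'<\varepsilon$ with $cI(1+\varepsilon')>\frac12$. For $cn\ell\le V\le2n^{88}$, put $\theta=cn\ell/V\le1$ and $a=\pm\theta\varepsilon'$.

The function $f(s)=(1\pm\varepsilon')\ln(1+s)-s$ is concave, with $f(0)=0$ and $f(\pm\varepsilon')=I(1\pm\varepsilon')\ge I(1+\varepsilon')$. Hence $Vf(a)\ge cI(1+\varepsilon')n\ell$. With $\lambda=\ln(1+a)$, inequality (3) now gives
$$\max_x\lambda N_V(x)<\lambda(1\pm\varepsilon')V .$$
The two signs together give $\eta_L(V)\le\varepsilon'$.

Take a union bound over the $O(\ell^2)$ volumes $cn\ell(1+1/\ell)^i$ in this range. Monotonicity of $N_V$ handles the intermediate volumes, and (b) handles the larger ones. Thus $\Phi_L(\varepsilon)\le cn\ell$ with probability $1-o(1)$. ∎

## V. A converse

We now show that (2) is an equality up to the value of $\lambda$ at which the torus runs out of buckets.

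**Theorem V.1.** *Fix $c>0$ and $\lambda$ with $cI(e^\lambda)<\frac12$, and let $V=cn\ell$. Then, in probability,*
$$\frac1V\ln\int e^{\lambda N_V(x)}dx\longrightarrow e^\lambda-1 .$$

*Proof.* Only the lower bound for $\lambda\ne0$ is needed. Choose $\beta$ and $\delta$ with $cI(e^\lambda)<\beta<\frac12-2\delta$. Run the process with volume $Ve^{-\epsilon_n}$ if $\lambda>0$, and with $Ve^{\epsilon_n}$ if $\lambda<0$. By (12), it suffices to prove that $\int e^{Y_T}dx\ge e^{aV-o(n\ell)}$ with probability $1-o(1)$.

For each $x$, let $\mathcal E_t(x)=\exp(M_t-\frac12\langle M\rangle_t)$. Stop this process at $\tau$, when the shift ceases to be generic, or when it reaches $n^{\beta n}$, whichever comes first. Then $Z_t=\int\mathcal E_t(x)\,dx$ is a bounded positive martingale with $Z_0=1$.

*The martingale $Z$ stays above $e^{-n}$.* By the stochastic Fubini theorem, $d\langle Z\rangle_t/(Z_t^2dt)$ is the average of $\ell^6\kappa(h,h')$ over two independent shifts with density $\mathcal E_t/Z_t$. Here $h$ and $h'$ are as in the proof of Proposition III.5, and are set to zero for stopped shifts.

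While $Z_t\ge e^{-n}$, this density is at most $e^nn^{\beta n}$. The nongeneric pairs therefore have probability at most
$$4\xi^ne^{\ell^3}e^nn^{\beta n}\le n^{-\delta n}.$$
At regular times, (6) applies to all other pairs. Irregular times are again negligible. So, until $Z$ first reaches $e^{-n}$, we have $\int d\langle Z\rangle/Z^2\le\Delta$. Since
$$d\ln Z=dZ/Z-\tfrac12d\langle Z\rangle/Z^2,$$
Doob's inequality shows that $Z_T\ge e^{-n}$ with probability $1-o(1)$.

*Stopped shifts contribute little.* On $\mathcal G$, a shift stopped before $T$ either belongs to one of Events 1–3 or has reached $n^{\beta n}$. The expected contribution of Events 1–3 to $Z_T$ is at most
$$n^{\beta n}\big(n^{-(1/2-2\delta)n}+2e^{-n\ell^2}\big)=n^{-\Omega(n)}.$$

In the remaining case, (11) and Lemma III.4 give $Y_t\ge aV+\beta n\ell-o(n\ell)$ at some time $t$. For $\nu>1$, let $Y^{(\nu)}$ be the process with $\nu\lambda$ in place of $\lambda$. Convexity gives $(1+au)^\nu\le1+(e^{\nu\lambda}-1)u$, so $Y^{(\nu)}_t\ge\nu Y_t$. Consequently,
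$$Y^{(\nu)}_t-Y^{(\nu)}_0\ge(F(\nu)-o(1))n\ell,\qquad F(\nu)=\nu(ca+\beta)-c(e^{\nu\lambda}-1).$$
We have $F(1)=\beta$ and $F'(1)=\beta-cI(e^\lambda)>0$. Choose $\nu$ with $\beta<F(\nu)<\frac34$. By Proposition III.5, the expected contribution of this case on $\mathcal G$ is at most $n^{(\beta-F(\nu)+o(1))n}$.

By Markov's inequality, with probability $1-o(1)$ the shifts that survive until $T$ contribute at least $e^{-n}/2$ to $Z_T$. For these shifts, (11) and Lemma III.4 give $e^{Y_T}\ge\mathcal E_Te^{aV-o(n\ell)}$. This proves the claim. ∎

### A. Largest and smallest buckets

For $c>0$, let $b_+(c)>1$ solve $cI(b)=\frac12$. Let $b_-(c)$ be the solution in $(0,1)$ if $c>\frac12$, and put $b_-(c)=0$ otherwise.

**Theorem V.2.** *Fix $c>0$, and let $V=cn\ln n$ and $L\sim\mu_n$. Then, in probability,*
$$\max_xN_V(x)/V\to b_+(c),\qquad \min_xN_V(x)/V\to b_-(c).$$
*In particular, $D_\infty\to\ln b_+(c)$.*

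*Proof.* Inequality (3) with $\lambda=\ln b_+$ gives $\max N_V\le(b_++o(1))V$. When $b_->0$, the choice $\lambda=\ln b_-$ gives $\min N_V\ge(b_--o(1))V$.

Conversely, fix $1<b<e^{\lambda_1}<e^{\lambda_2}<b_+$. If $\max N_V\le bV$, then
$$\frac1V\ln\int e^{\lambda_2N_V}dx\le\frac1V\ln\int e^{\lambda_1N_V}dx+(\lambda_2-\lambda_1)b .\tag{14}$$
But $e^{\lambda_2}-e^{\lambda_1}>(\lambda_2-\lambda_1)b$. By Theorem V.1, inequality (14) therefore has probability $o(1)$. For the minimum, use the same argument with $b_-<e^{\lambda_2}<e^{\lambda_1}<b<1$. ∎

*Proof of the lower bound in Theorem III.1.* If $c<1/(2I(1+\varepsilon))$, then $b_+(c)>1+\varepsilon$. By Theorem V.2, $\Phi_L(\varepsilon)\ge cn\ell$ with probability $1-o(1)$. ∎

**Corollary V.3.** *There are lattice coverings of $\mathbb R^n$ by equal balls with density $(\frac12+o(1))n\ln n$ in which no point is covered more than $(\frac e2+o(1))n\ln n$ times.*

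*Proof.* Let $c$ decrease to $\frac12$ sufficiently slowly in Theorem V.2. We have $b_-(c)>0$ for $c>\frac12$, and $b_+(\frac12)=e$. ∎

## VI. Concluding remarks

At densities of order $n\ln n$, the extreme multiplicities of a random lattice match those of $n^{n/2}$ independent Poisson variables. Since $\mu_n$ is invariant under $SL_n(\mathbb R)$, all our results also hold for ellipsoids of any fixed shape.

The converse concerns random lattices. The least density of a smooth sphere covering by an arbitrary lattice remains between $\Omega(n)$ and the value in Theorem III.1.

We do not treat general convex bodies. For them the kernel $\kappa$ involves the outer normals of the body, and many lattice points may share one normal. It would be interesting to find a substitute for Proposition III.3(d) in that setting.

## Appendix: Proof of Proposition III.3

Property (a) fails with probability at most $0.9^ne^{\ell^3}$, by Proposition II.1. Property (b) fails with probability at most $n^{-11}$, by Proposition II.2 with $\varepsilon=1/n$. We impose one more condition and derive (c) and (d) from it.

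Put $k=\lfloor n/\sqrt\ell\rfloor$ and
$$s_j=2\ln j+8+2j(\ell^3+\ell)/n\qquad(1\le j\le k).$$
Thus $s_j\le\ell^3$, and $s_j\le2\ln j+9$ for $j\le\sqrt n$. Write $\|\cdot\|_4$ for the Schatten 4-norm. Let $\mathcal A_j$ be the set of $n\times j$ matrices $Y$ whose singular values lie in $[1-10^{-5},1+10^{-5}]$ and which satisfy $|\|Y\|_4-(j+j^2/n)^{1/4}|\le1$. Given $x,x'$, let
$$\Omega=\big(B_R\cap((L+x)\cup(L+x'))\big)\setminus\{0\}.$$

**Lemma A.1.** *With probability at least $1-e^{-n}$, the following holds for all $x,x'$ and all linearly independent $p_1,\dots,p_j\in\Omega$ with $j\le k$. Writing $X=(\hat p_1,\dots,\hat p_j)$,*
$$\sum_i(1-|p_i|^2/R^2)\le s_j,\qquad \operatorname{dist}_F(X,\mathcal A_j)\le4\sqrt{s_j}.\tag{15}$$

*Proof.* Let $\gamma$ be the law of a matrix with independent $N(0,1/n)$ entries. Then $\gamma(\mathcal A_j)\ge\frac12$ for large $n$. For the singular values this follows from [4, Theorem II.13]. For the 4-norm it follows from Gaussian concentration and the identity $\mathbb E\|Y\|_4^4=j+j(j+1)/n$.

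Divide the points into $d\le2$ nonempty groups according to their translate, and let $X_0=(p_1,\dots,p_j)/R$. Choose a block-diagonal orthogonal matrix whose columns include the normalized indicators of the groups. Multiplying $X_0$ by it gives, after reordering, a matrix $(W,W')$, where $W'$ consists of the $d$ columns produced by the indicators.

The matrix $W$ is a linear function of $j-d$ independent lattice vectors $z$, namely the differences from the last point of each group. If the groups have sizes $j_i$, then
$$dz=R^{n(j-d)}\prod_ij_i^{n/2}\,dW .$$
Also $\|W\|_F^2\le\|X_0\|_F^2\le j$.

Let $\mathcal A'$ be the projection of $\mathcal A_j$ to the first $j-d$ columns, so that $\gamma(\mathcal A')\ge\frac12$. Let $\mathcal B$ consist of the matrices $W$ with $\|W\|_F^2\le j$ for which $j-\|W\|_F^2>s_j$ or $\operatorname{dist}_F(W,\mathcal A')^2>s_j$. If $j=d$, there is nothing to exclude.

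Stirling's formula gives $R^n(2\pi e/n)^{n/2}\le ne^{\ell^3}$. By Proposition II.1, the expected number of tuples $z$ with $W\in\mathcal B$ is at most
$$(ej)^n(ne^{\ell^3})^j\int_{\mathcal B}e^{-n(j-\|W\|_F^2)/2}d\gamma\le2(ej)^n(ne^{\ell^3})^je^{-ns_j/2}=2e^{-3n}.$$
The inequality uses Gaussian isoperimetry. Summing over the group sizes, we find that with probability at least $1-e^{-n}$ there is no such tuple.

On this event $j-\|W\|_F^2\le s_j$, which proves the first claim. It also gives $\|W'\|_F^2\le s_j$ and $\|X-X_0\|_F^2\le s_j$. The set $\mathcal A_j$ is invariant under right multiplication by orthogonal matrices, and the columns of its members have length at most $2$. Hence
$$\operatorname{dist}_F(X,\mathcal A_j)\le3\sqrt{s_j}+2\sqrt2\le4\sqrt{s_j}.\qquad∎$$

Call $L$ *regular* if it satisfies (a), (b), and the conclusion of Lemma A.1. From now on, $L$ is regular.

For an independent set $F\subset\Omega$ with $|F|\le j\le k$, let $\Sigma_F=\sum_{p\in F}\hat p\hat p^{\mathsf T}$, and let $\Pi_F$ be the projection onto the span of $F$. By (15) and Mirsky's inequality [8], the singular values $\sigma_i$ of the associated matrix $X$ satisfy $|\sigma_i-1|\le10^{-5}+d_i$, with $\sum d_i^2\le16s_j$. Thus $|\sigma_i^2-1|\le10^{-4}+Cd_i^2$. Writing $\|\cdot\|_1$ for the trace norm, we obtain
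$$\Sigma_F-\Pi_F=E_1+E_2,\qquad\|E_1\|_{\rm op}\le10^{-4},\qquad\|E_2\|_1\le Cs_j .\tag{16}$$
In particular, $\|\Sigma_F\|_{\rm op}\le Cs_j$.

Call $P\subset\Omega$ *separated* if $|\langle\hat p,\hat q\rangle|\le0.99$ for all distinct $p,q\in P$. The next lemma extends the reach of universality to dependent tuples.

**Lemma A.2.** *A separated set of rank $j\le k$ has at most $j+n^{o(1)}$ points.*

*Proof.* Let $B$ be a basis of the set $P$, and let $Q$ be a basis of $P\setminus B$. We first show that $|Q|\le Cs_j^2$.

Put $\alpha_q(F)=\sum_{p\in F}\langle\hat p,\hat q\rangle^2$. If $F\subset P$ is independent and its span contains $Q$, then (16), applied to $F$ and to $Q$, gives
$$\sum_{q\in Q}|\alpha_q(F)-1|\le\Gamma:=10^{-4}|Q|+Cs_j^2 .\tag{17}$$

Given $B_1\subset B$, extend it by a set $J\subset Q$ to a basis of $B_1\cup Q$. We have
$$0\le\alpha_q(J)-\mathbf 1_{q\in J}\le\alpha_q(Q)-1 .$$
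Applying (17) to $F=B_1\cup J$ and to $F=Q$, we obtain
$$\sum_{q\in Q}\operatorname{dist}(\alpha_q(B_1),\{0,1\})\le2\Gamma .\tag{18}$$

Now choose $B_1$ uniformly at random. Suppose that $\alpha=\alpha_q(B)$ is within $10^{-3}$ of $1$. By separation,
$$\mathbb E[\alpha_q(B_1)(\alpha-\alpha_q(B_1))]=\frac14\Big(\alpha^2-\sum_{p\in B}\langle\hat p,\hat q\rangle^4\Big)\ge\frac\alpha4(\alpha-0.99^2).$$
It follows that $\mathbb E\min\{\alpha_q(B_1),\alpha-\alpha_q(B_1)\}\ge0.004$, and hence $\mathbb E\operatorname{dist}(\alpha_q(B_1),\{0,1\})\ge10^{-3}$.

Each $q\in Q$ therefore contributes at least $10^{-3}$ either to (17) with $F=B$ or to the expectation of (18). Thus $10^{-3}|Q|\le3\Gamma$, which gives $|Q|\le Cs_j^2$.

Let $\pi(j)$ be the largest size of a separated set of rank at most $j$. We have shown that $\pi(j)\le j+\pi(Cs_j^2)$. Packing on the unit sphere gives $\pi(j)\le16^j$. Applying the recursion twice yields
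$$\pi(j)\le j+C\ell^6+16^{C(\ln\ell)^2}=j+n^{o(1)}.\qquad∎$$

**Lemma A.3.** *If $P$ is separated, $h\in[0,1]^P$, and $\sum h_p\le n\ell^4$, then $|\kappa(h,h)-\sum h_p^2|\le n^{0.8}$.*

*Proof.* For $S\subset P$, let
$$G(S)=\sum_{p\ne q\in S}\big(\langle\hat p,\hat q\rangle^2-1/n\big).$$
If $S$ is independent and has size $j\le k$, then $G(S)=\|X\|_4^4-j-j(j-1)/n$. Hence $|G(S)|\le Cn^{3/4}\ell^2$ by (15).

Any $S$ of size at most $k$ consists of a basis and $n^{o(1)}$ further points, by Lemma A.2. By (16), each further point changes $G$ by at most $n^{o(1)}$. Thus $|G(S)|\le n^{0.76}$. For larger sets we average over subsets of size $k$. For every $S\subset P$ we obtain
$$|G(S)|\le n^{0.76}\Big(1+\frac{|S|(|S|-1)}{k(k-1)}\Big).$$

Include each $p$ in $S$ independently with probability $h_p$. Then
$$\kappa(h,h)-\sum h_p^2=\frac n{n-1}\mathbb EG(S),\qquad\mathbb E[|S|(|S|-1)]\le n^2\ell^8 ,$$
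and the claim follows. ∎

*Completion of the proof.* Call a point *inner* if $|p|\le0.9R$. The first inequality in (15) excludes $100$ independent inner points. By (a) and packing, each translate therefore has $O(1)$ inner points.

Let $p,q\in\Omega$ be distinct non-inner points with $|\langle\hat p,\hat q\rangle|>0.99$. Call such a pair *close*. For a suitable sign,
$$|p\pm q|^2=(|p|-|q|)^2+|p||q||\hat p\pm\hat q|^2\le0.03R^2 .\tag{19}$$
By (a), each coset of $L$ contains at most one vector this short. Within one translate, the close pairs thus have a common sum and form a matching. The non-inner points of one translate in $B_R$ therefore split into two separated sets. By Lemma A.2,
$$\text{a subset of }(L+x)\cap B_R\text{ of rank }j\le k\text{ has at most }2j+n^{o(1)}\text{ points}.\tag{20}$$

If $v(p)<-\ell^2$, then $1-|p|^2/R^2\ge(2\ell^3+1.9\ell^2)/n$. By (15), such points have rank at most $3n/\ell<k$. Together with (20), this proves (c).

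For (d), we use the seminorm $\|h\|=\kappa(h,h)^{1/2}$, which satisfies $\|h\|\le\sum h_p$. The inner points and the points outside $B_R$ carry a part of $h$ of seminorm $O(1)$. The rest is $h_1+h_2$, with each part supported on a separated set. Lemma A.3 and the inequality $\|h_1+h_2\|^2\le2\|h_1\|^2+2\|h_2\|^2$ now give (4). They also give $\|h\|^2\le Cn\ell^3$.

Finally, suppose that $x$, or the pair $(x,x')$, is generic. In the first case take $x'=x$. Up to sign, the short vector $z=p\pm q$ in (19) has at most four possible values, one in each of the cosets $2x+L$, $2x'+L$, and $x\pm x'+L$. By genericity, each value that occurs has length at least $\xi R$.

Since $\langle p,z\rangle\pm\langle q,z\rangle=|z|^2$, one point of each close pair belongs to
$$D=\{p\in\Omega:|\langle\hat p,\hat z\rangle|\ge\xi/2\text{ for one of these }z\}.$$
By (16), the rank of $D$ is at most $C\ell^3/\xi^2<k$. Hence $|D|\le C\ell^3n^{1-2\delta}$ by (20). Splitting into separated sets and applying Lemma A.3, we see that the parts of $h$ and $h'$ on $D$ have squared seminorm at most $n^{1-3\delta/2}$.

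Remove $D$, the inner points, and the points outside $B_R$. By the Cauchy–Schwarz inequality, this changes the quantities in (5) and (6) by $O(n^{1-3\delta/4}\ell^2)$. The remaining points form a separated set. Lemma A.3 applied to $h$ gives (5). Applied to $h$, $h'$, and $h+h'$, it gives (6). ∎

The facts about continuous martingales used in Sections III and V can be found in [9].
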